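# An Ax–Schanuel theorem for the periods of ordinary abelian varieties in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Schanuel type inequality for the multiplicative periods of ordinary abelian varieties and of their points in characteristic $p$, with no algebraicity assumption on the moduli. We deduce the Ax–Schanuel theorem for the $j$-function and the Tate uniformization, the Mahler–Manin conjecture in every dimension in the form of algebraic independence, and an Ax–Schanuel theorem for Serre–Tate coordinates.

*2020 Mathematics Subject Classification.* 11J89 (primary), 11G10, 14G17 (secondary).

## 1. Introduction

**Motivation 1.1.** The Mahler–Manin conjecture, proved in [2], says that the period of a Tate curve with algebraic $j$-invariant is transcendental. It is the first case of a Schanuel type conjecture, due to André and made explicit in [3], on the transcendence degree of fields generated by moduli, periods and logarithms of points. Its counterparts for complex analytic functions are the Ax–Schanuel theorems of Ax [1], Pila and Tsimerman [13], and Mok, Pila and Tsimerman [11].

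In characteristic $p$ the first case was settled by Voloch [17], who also showed that the Tate parameter of an algebraic point of infinite order is transcendental. Thakur [16] gave a second proof for the period. These results concern algebraic curves, and one element at a time. The methods of characteristic zero do not carry over, because a derivation only sees a period modulo $p$-th powers. Kowalski [8] proved a version of Ax's theorem in characteristic $p$ for formal maps which are limits of rational maps. Periods are such limits only after passing to an infinite separable extension. As far as we know, the Schanuel problem in characteristic $p$ has remained open both for the Tate uniformization and for Serre–Tate coordinates. In this paper we solve it.

In the rest of this chapter we state three concrete results, and then the theorem from which they follow.

**Notation 1.2.** Let $C$ be an algebraically closed field of characteristic $p$. For $0\ne q\in tC[[t]]$ let $j(q)$ be the $j$-invariant of the Tate curve $\mathbb G_m/q^{\mathbb Z}$. Fix a Weierstrass model $E_q$ over $C(j(q))$ with this invariant, and an isomorphism between $E_q$ and the Tate curve over the separable closure of $C((t))$. For $u\in C((t))^*$ not in $q^{\mathbb Z}$ let $x(u,q)$ be the abscissa of the corresponding point of $E_q$.

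**Theorem 1.3.** *Let $n\ge1$ and let $q_1,\dots,q_n\in tC[[t]]$ be non-zero, with $q_i^a\neq q_l^b$ whenever $i\ne l$ and $a,b>0$. For each $i$ let $u_{i1},\dots,u_{ir_i}\in C((t))^*$ be such that $q_i,u_{i1},\dots,u_{ir_i}$ are multiplicatively independent. Then*
$$\operatorname{trdeg}_C C\big(q_i,\ j(q_i),\ u_{ik},\ x(u_{ik},q_i)\big)_{i,k}\ \ge\ 1+\sum_{i=1}^n(1+r_i).$$

When every $r_i$ is zero this is the analogue of the theorem of [13]. If the $j(q_i)$ and $x(u_{ik},q_i)$ are algebraic over $C(t)$, the bound is attained, and the $q_i$ and $u_{ik}$ are algebraically independent over $C(t)$. If instead the $q_i$ and $u_{ik}$ are algebraic, then the $j(q_i)$ and $x(u_{ik},q_i)$ are algebraically independent over $C(t)$.

The next result applies, for example, to the period matrix of every Mumford curve defined over a global function field.

**Theorem 1.4.** *Let $A=\mathbb G_m^g/\Lambda$ be an abelian variety over $C((t))$ with split toric reduction. Let $a_1,\dots,a_r\in A(C((t)))$ have lifts $\tilde a_k\in (C((t))^*)^g$. Let $\Pi$ be the group generated by the coordinates of the $\tilde a_k$ and of the elements of $\Lambda$. If $A$ and the $a_k$ are defined over an algebraic extension of $C(t)$, then*
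$$\operatorname{trdeg}_{C(t)}C(t)(\Pi)=\operatorname{rank}\ \Pi/(\Pi\cap C^*).$$

**Notation 1.5.** Let $\mathcal A$ be the moduli space over $C$ of principally polarized abelian varieties of dimension $g$ with full level structure of a level at least $3$ and prime to $p$. Let $s\in\mathcal A(C)$ be ordinary and put $N=g(g+1)/2$. Serre–Tate coordinates $z_1,\dots,z_N$ identify the formal completion $\widehat{\mathcal A}_s$ with $\widehat{\mathbb G}_m^N$ (see [7]).

For an integral closed formal subscheme $Z\subseteq\widehat{\mathcal A}_s$ let $\tau(Z)$ be the dimension of the smallest formal subtorus containing $Z$. For an irreducible subvariety $Y\subseteq \mathcal A$ through $s$ let $\tau(Y)$ be the value of $\tau$ on a formal branch of $Y$ at $s$. By Lemma 6.1 it does not depend on the branch. We say that $Y$ is *Tate-linear* at $s$ if $\tau(Y)=\dim Y$, that is, if its branches are formal subtori.

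**Theorem 1.6.** *Let $Z$ be as above. Let $Y$ be its Zariski closure in $\mathcal A$, and let $V$ be the Zariski closure in $\mathcal A\times\mathbb G_m^N$ of the graph of $(z_1,\dots,z_N)|_Z$. The following holds:*

(i) *we have $\dim V\ge\dim Z+\tau(Y)$,*

(ii) *we have $\tau(Y)-\dim Y\le\tau(Z)-\dim Z$,*

(iii) *if $Z$ is a formal branch of an algebraic subvariety of $\mathbb G_m^N$, then $Y$ is Tate-linear at $s$.*

Claims (i) and (iii) are the analogues of the Ax–Schanuel and Ax–Lindemann theorems, with formal subtori in the role of weakly special subvarieties. Tate-linear subvarieties were introduced by Chai [4]. His conjecture that they are special is neither used nor proved here. The invariant $\tau(Y)$ is related to $p$-adic monodromy in [5], and Zariski closures of formal subtori are studied by monodromy methods in [6].

**Definition 1.7.** Let $L$ be a separably closed field of characteristic $p$ such that $C=\bigcap_m L^{p^m}$. For a subfield $K\subseteq L$ finitely generated over $C$, let $K^s$ be its separable closure in $L$, and put
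$$\rho(K)=\limsup_{m\to\infty}\frac1m\log_p\,[KL^{p^m}:L^{p^m}].$$
This number replaces the rank of the Jacobian matrix in Ax's theorem.

For every field $k$ of characteristic $p$ let $\widehat k=\varprojlim_m k^*/k^{*p^m}$. We write this $\mathbb Z_p$-module additively, and $[u]$ denotes the class of $u\in k^*$.

Let $M$ be a $1$-motive $[\mathbb Z^r\to A]$ over $L$ with $A$ ordinary, that is, an ordinary abelian variety together with $r$ points. Its $p$-divisible group determines two free $\mathbb Z_p$-modules $T$, $T'$ and a map
$$\Phi_L:T\otimes T'\longrightarrow\widehat L,$$
which we recall in Definition 4.1. We call $u\in L^*$ a *period* of $M$ if $[u]$ lies in the image of $\Phi_L$. Let $\delta_L(M)$ be the rank of this image.

If $M$ is defined over $K$ as above, there is also a map $\Phi_{K^s}$ with values in $\widehat{K^s}$. Let $\delta(M)$ be the rank of its image. By Lemma 2.1(iii) it is independent of $K$. Clearly $\delta(M)\ge\delta_L(M)$.

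**Theorem 1.8.** *Let $u_1,\dots,u_e$ be periods of $M$ which generate a subgroup of rank $n$ in $L^*/C^*$. Let $K\subseteq L$ be a finitely generated extension of $C$ which contains the $u_i$ and over which $M$ is defined. Then*
$$\operatorname{trdeg}_CK\ \ge\ n+\delta(M)-\delta_L(M)+\rho(K).$$
*In particular $\operatorname{trdeg}_CK\ge n+\rho(K)$. If the classes $[u_i]$ span the image of $\Phi_L$, then $\operatorname{trdeg}_CK\ge\delta(M)+\rho(K)$.*

**Contents 1.9.** In the second chapter we collect elementary facts on the modules $\widehat k$. In the third chapter we bound the kernel of $\widehat{K^s}\to\widehat L$, which is the main step. In the fourth chapter we separate periods from elements of $K^*$ using the weights of Frobenius, and prove Theorem 1.8. The fifth chapter contains the proofs of Theorems 1.3 and 1.4, and the last one the proof of Theorem 1.6.

## 2. Completed multiplicative groups

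**Lemma 2.1.** *Let $k$ be a field of characteristic $p$. The following holds:*

(i) *the module $\widehat k$ is torsion-free, $\bigcap_mp^m\widehat k=0$, and $\widehat k/p\widehat k=k^*/k^{*p}$,*

(ii) *if $k'/k$ is separable, then $\widehat k\to\widehat{k'}$ is injective,*

(iii) *if $k'/k$ is finitely generated, then $\widehat{k^s}\to\widehat{k'^s}$ is injective,*

(iv) *if $K$ is finitely generated over $C$ and $u_1,\dots,u_e\in K^*$ generate a subgroup of rank $n$ in $K^*/C^*$, then the $[u_i]$ span a $\mathbb Z_p$-module of rank $n$ in $\widehat{K^s}$.*

**Proof.** Claim (i) holds because $p$-th roots in $k^*$ are unique. Claim (ii) holds because $k\cap k'^{p^m}=k^{p^m}$ for separable extensions.

For (iii) choose a finite purely inseparable extension $k_1/k$ such that $k_1k'$ is separable over $k_1$, and choose $f$ with $k_1^{p^f}\subseteq k$. If $a\in k^s$ is a $p^m$-th power in $k'^s$, then by separability it is a $p^m$-th power in $k_1k^s$. Hence $a^{p^f}$ is a $p^m$-th power in $k^s$. So the kernel is killed by $p^f$, and it is zero by (i).

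Finally $K^*/C^*$ is a free abelian group, as it embeds in the divisor group of a normal projective model of $K$. So the $u_i$ lie in a finitely generated direct summand of it. Since $C^*$ is $p$-divisible, the $[u_i]$ span a module of rank $n$ in $\widehat K$. Now apply (ii). $\square$

**Lemma 2.2.** *If $K\neq C$, then $\rho(K)\ge1$.*

**Proof.** An element of $K$ outside $C$ has the form $y^{p^i}$ with $y\in L-L^p$. Its degree over $L^{p^m}$ is $p^{m-i}$ for $m\geq i$. $\square$

**Lemma 2.3.** *Let $(R,\mathfrak m)$ be a complete Noetherian local domain over $C$ with residue field $C$. Let $L$ be the separable closure of its fraction field. The following holds:*

(i) *we have $\bigcap_mL^{p^m}=C$,*

(ii) *the map $1+\mathfrak m\to\widehat L$ is $\mathbb Z_p$-linear and injective,*

(iii) *if $K$ contains a set of generators of $\mathfrak m$, then $\rho(K)=\dim R$.*

**Proof.** The ring $R$ is finite over a power series ring $C[[t_1,\dots,t_h]]$, where $h=\dim R$. Let $F$ be the fraction field of the latter and let $F^s$ be its separable closure in $L$. By unique factorization $\bigcap_mF^{p^m}=C$.

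There is an $f$ with $L^{p^f}\subseteq F^s$. So every $a\in\bigcap_m L^{p^m}$ lies in $\bigcap_m(F^s)^{p^m}$, and so do its conjugates over $F$. The coefficients of its minimal polynomial therefore lie in $F\cap(F^s)^{p^m}=F^{p^m}$ for every $m$. Hence $a\in C$, which proves (i).

For $z\in1+\mathfrak m$ and $c\in\mathbb Z_p$, the class of $z^c$ modulo $p^m$-th powers depends only on $c$ modulo $p^m$. The kernel of $L^*\to\widehat L$ is $C^*$ by (i). This proves (ii).

Generators of $\mathfrak m$ generate $R$ as an algebra over $R^{p^m}$. So in case (iii) we have $KL^{p^m}=L$. The degree of imperfection does not change in finite or in separable algebraic extensions. Hence $[L:L^{p^m}]=[F:F^{p^m}]=p^{mh}$. $\square$

## 3. Classes which vanish in a larger field

The theorem of this chapter is close in spirit to the main result of [8], in the case of a torus. We need it over a separably closed field, and give a direct proof. As in Ax's argument [1], the point is that certain linear relations between logarithmic forms have constant coefficients.

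**Lemma 3.1.** *Let $k\supseteq C$ be a field, and let $x_1,\dots,x_n\in k^*$ be linearly independent over $\mathbb F_p$ in $k^*/k^{*p}$. Then the forms $dx_i/x_i\in\Omega^1_k$ are linearly independent over $C$.*

**Proof.** Suppose that $\sum a_i\,dx_i/x_i=0$ is a non-trivial relation over $C$ with the fewest terms, scaled so that one coefficient is $1$. The Cartier operator gives $\sum a_i^{1/p}dx_i/x_i=0$. The difference of the two relations is shorter, so every $a_i$ lies in $\mathbb F_p$. Then $d(\prod x_i^{a_i})=0$, so $\prod x_i^{a_i}$ is a $p$-th power. This is a contradiction. $\square$

**Theorem 3.2.** *Let $K\subseteq L$ be finitely generated of transcendence degree $d$ over $C$. Then the kernel $\Xi$ of $\widehat{K^s}\to\widehat L$ is a free $\mathbb Z_p$-module of rank at most $d-\rho(K)$.*

**Proof.** Put $k=K^s$, so that $[k:k^p]=p^d$. Let $\xi_1,\dots,\xi_n\in\Xi$ be linearly independent in $\Xi/p\Xi$. We first show that $n\le d-\rho(K)$. Since $\widehat L$ is torsion-free, $\Xi\cap p\widehat k=p\Xi$. So the $\xi_i$ are linearly independent in $k^*/k^{*p}$.

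For $m\ge1$ choose $x_{i,m}\in k^*$ representing $\xi_i$ modulo $p^m$-th powers, and put
$$k_m=k^{p^m}(x_{1,m},\dots,x_{n,m}).$$
This field does not depend on the representatives, and $k_{m+1}\subseteq k_m$. Because the $\xi_i$ vanish in $\widehat L$, we have
$$C\subseteq k_m\subseteq L^{p^m},\qquad\text{and hence}\qquad\bigcap_mk_m=C.\tag{3.2.1}$$

The $k_m$-vector space $\Omega^1_{k_m/k^{p^m}}$ is spanned by the $n$ forms $dx_{i,m}/x_{i,m}$. Let $W_m\subseteq k_m^n$ be the space of linear relations between them. The quotient $x_{i,m+1}/x_{i,m}$ lies in $k^{p^m}$. So the natural map
$$\Omega^1_{k_{m+1}/k^{p^{m+1}}}\longrightarrow\Omega^1_{k_m/k^{p^m}}$$
takes $dx_{i,m+1}/x_{i,m+1}$ to $dx_{i,m}/x_{i,m}$. Therefore $W_{m+1}\subseteq W_m$. The $k$-spans of the $W_m$ form a decreasing sequence of subspaces of $k^n$, so they are equal to a fixed subspace $W$ for all large $m$.

For every large $m$ the space $W$ is spanned by vectors in $k_m^n$. Hence its reduced row echelon basis has entries in $k_m$ for every large $m$. By (3.2.1) these entries lie in $C$. On the other hand the map $\Omega^1_{k_m/k^{p^m}}\to\Omega^1_{k/k^{p^m}}=\Omega^1_k$ shows that every vector of $W$ is a relation between the forms $dx_{i,1}/x_{i,1}$ in $\Omega^1_k$. By Lemma 3.1 we get that $W=0$.

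So for large $m$ the space $\Omega^1_{k_m/k^{p^m}}$ has dimension $n$. By the correspondence between differential bases and $p$-bases ([10], §26) this means that $k_m$ has degree $p^n$ over $k^{p^m}k_m^p$. The $x_{i,m}$ also represent the $\xi_i$ modulo $p^{m-1}$-th powers, so
$$k^{p^m}k_m^p=k^{p^m}(x_{1,m}^p,\dots,x_{n,m}^p)=k_{m-1}^p.$$
Computing the degree of $k$ over this field in two ways, we find
$$p^n\,[k:k_m]=[k:k_{m-1}^p]=[k:k^p]\,[k^p:k_{m-1}^p]=p^d\,[k:k_{m-1}].$$
Hence there is a constant $c>0$ such that $[k:k_m]=c\,p^{m(d-n)}$ for all large $m$. By (3.2.1) we have $[KL^{p^m}:L^{p^m}]\le[k:k_m]$. Therefore $\rho(K)\le d-n$.

It follows that $\Xi/p\Xi$ has dimension at most $d-\rho(K)$. Let $\xi_1,\dots,\xi_n$ lift a basis of it. By successive approximation every element of $\Xi$ is congruent to a $\mathbb Z_p$-linear combination of the $\xi_i$ modulo $\bigcap_mp^m\widehat k=0$. So the $\xi_i$ generate $\Xi$, which is torsion-free by Lemma 2.1(i). $\square$

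## 4. The period pairing

**Definition 4.1.** Let $M=[\mathbb Z^r\to A]$ be a $1$-motive over a separably closed field $k$ of characteristic $p$, with $A$ ordinary. Let $a(c)\in A(k)$ be the image of $c\in\mathbb Z^r$. The finite group scheme $M[p^m]$ is an extension of $(\mathbb Z/p^m)^r$ by $A[p^m]$. Its fibre over the class of $c$ is the scheme of $p^m$-division points of $a(c)$. Its identity component is $A[p^m]^0$, which is diagonalizable. Put
$$T=T(M)=\varprojlim_m\pi_0(M[p^m]),\qquad T'=T'(A)=\operatorname{Hom}(A[p^\infty]^0,\mu_{p^\infty}).$$
The module $T(M)$ is an extension of $\mathbb Z_p^r$ by the étale Tate module $T(A)$. By Cartier duality $T'(A)=T(A^\vee)$.

An element $x\in T$ is a compatible system of components $x_m$ of $M[p^m]$, and each $x_m$ is a torsor under $A[p^m]^0$. Pushing it out by $y\in T'$ gives a class in $H^1_{fl}(k,\mu_{p^m})=k^*/k^{*p^m}$. These classes define an element $\Phi_k(x\otimes y)\in\widehat k$, which is bilinear in $x$ and $y$.

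The construction commutes with extensions of separably closed fields, which change neither $T$ nor $T'$. If $M$ is defined over a subfield of $k$, then $\Phi_k$ is equivariant for the automorphisms of $k$ over this subfield. For a direct sum of $1$-motives the image of $\Phi_k$ is the sum of the images for the summands.

**Examples 4.2.** We use two standard descriptions of this pairing. Signs play no role.

(a) Let $A=\mathbb G_m^g/\Lambda$ and $\tilde a_1,\dots,\tilde a_r$ be as in Theorem 1.4, but without the algebraicity assumption. Then $M$ has the same $p$-divisible group as $[\Lambda\oplus\mathbb Z^r\to\mathbb G_m^g]$, where the basis of $\mathbb Z^r$ maps to the $\tilde a_k$ (see [14]). Hence $T=(\Lambda\oplus\mathbb Z^r)\otimes\mathbb Z_p$, the module $T'$ is spanned by the characters $\chi$ of $\mathbb G_m^g$, and $\Phi(\lambda\otimes\chi)=[\chi(\lambda)]$. So the elements of $\Pi$ are periods, and their classes span the image of $\Phi$.

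(b) Let $R$ be an integral quotient of $\widehat{\mathcal O}_{\mathcal A,s}$ and let $A$ be the pull-back of the universal abelian scheme. The Serre–Tate coordinates describe the class of the connected-étale sequence of $A[p^\infty]$ (see [7]). So the images of $z_1,\dots,z_N$ in $1+\mathfrak m$ are periods of the generic fibre, and their classes span the image of $\Phi$.

**Notation 4.3.** Let $M$, $K$ and $u_1,\dots,u_e$ be as in Theorem 1.8. Choose finitely generated fields $C_0\subseteq C$ and $C_0\subseteq K_0\subseteq K$ such that $M$ is defined over $K_0$, the $u_i$ lie in $K_0$, and
$$K=K_0C,\qquad \operatorname{trdeg}_{C_0}K_0=\operatorname{trdeg}_CK.$$
Let $\Sigma$ be the group of automorphisms of $K^s$ which fix $K_0$ pointwise and map $C$ onto itself. It acts on $\widehat{K^s}$, and it acts on $T$ and $T'$ through $\operatorname{Gal}(K_0^s/K_0)$. The map $\Phi_{K^s}$ is $\Sigma$-equivariant.

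We also choose a smooth connected $\mathbb F_p$-scheme $U$ with function field $K_0$, over which $A$ extends to an ordinary abelian scheme and the $r$ points extend to sections. The Galois action on $T$ and $T'$ factors through $\pi_1(U)$. Let $\kappa$ be the residue field of a closed point of $U$. The eigenvalues of its Frobenius element on $T(A)$ and $T'(A)$ are the $p$-adic unit eigenvalues of the Frobenius endomorphism of the fibre. By Weil's theorem they are algebraic numbers all of whose complex absolute values are $|\kappa|^{1/2}$.

**Lemma 4.4.** *The restriction map $\Sigma\to\operatorname{Gal}(K_0^s/K_0)$ is surjective.*

**Proof.** Let $\sigma$ be in the target, and extend it to the algebraic closure $\overline K_0$. It preserves $\overline C_0$, and its restriction to $\overline C_0$ extends to an automorphism of $C$. The fields $\overline K_0$ and $C$ are algebraically independent over the algebraically closed field $\overline C_0$, so they are linearly disjoint over it. We get an automorphism of $\overline K_0C$, which we extend to $\overline K$. It preserves $K=K_0C$, and therefore $K^s$. $\square$

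The use of the Galois action on the Kummer class of a period in the next proof goes back to Voloch [17].

**Proposition 4.5.** *The image of $\Phi_{K^s}$ contains no non-zero $\Sigma$-invariant element.*

**Proof.** By Lemma 4.4 there is a $\sigma\in\Sigma$ which acts on $T$ and $T'$ as the Frobenius element of a closed point of $U$. It acts trivially on $T/T(A)=\mathbb Z_p^r$. So its eigenvalues on $T\otimes T'$ have absolute value $|\kappa|$ or $|\kappa|^{1/2}$. Hence the characteristic polynomial $f$ of $\sigma$ on $T\otimes T'$ satisfies $f(1)\neq0$.

The operator $f(\sigma)$ kills the image of $\Phi_{K^s}$. So $f(1)$ kills its invariant elements, and these vanish because $\widehat{K^s}$ is torsion-free. $\square$

**Proof of Theorem 1.8.** Let $P\subseteq\widehat{K^s}$ be the image of $\Phi_{K^s}$, and let $Q\subseteq\widehat{K^s}$ be the $\mathbb Z_p$-span of the $[u_i]$. The rank of $P$ is $\delta(M)$ by definition, and the rank of $Q$ is $n$ by Lemma 2.1(iv). The group $\Sigma$ acts trivially on $Q$, so $P\cap Q=0$ by Proposition 4.5.

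Because the $u_i$ are periods, the image of $P\oplus Q$ in $\widehat L$ is the image of $\Phi_L$. So the kernel of $P\oplus Q\to\widehat L$ has rank $n+\delta(M)-\delta_L(M)$. By Theorem 3.2 this is at most $\operatorname{trdeg}_CK-\rho(K)$, which is the main inequality.

The first special case follows from $\delta(M)\ge\delta_L(M)$. If the $[u_i]$ span the image of $\Phi_L$, then $n\ge\delta_L(M)$, and the second special case follows. $\square$

## 5. Tate curves and abelian varieties with toric reduction

In this chapter $L$ is the separable closure of $C((t))$. By Lemma 2.3(i) it is a field of the kind considered in Definition 1.7.

**Proof of Theorem 1.4.** Let $n$ be the rank of $\Pi/(\Pi\cap C^*)$. Clearly the transcendence degree is at most $n$. Let $K$ be generated by $\Pi$ and a finite extension of $C(t)$ over which $A$ and the $a_k$ are defined. By Example 4.2(a), Theorem 1.8 and Lemma 2.2 we have $\operatorname{trdeg}_CK\ge n+1$. Since $K$ is algebraic over $C(t)(\Pi)$, the claim follows. $\square$

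**Notation 5.1.** Now assume the hypotheses of Theorem 1.3. Put $E_i=E_{q_i}$, and let $a_{ik}\in E_i(L)$ be the image of $u_{ik}$. For fixed $i$ the points $a_{i1},\dots,a_{ir_i}$ are linearly independent over $\mathbb Z$. Let $M_i=[\mathbb Z^{r_i}\to E_i]$ be the corresponding $1$-motive and put $M=\bigoplus_iM_i$.

Let $K$ be obtained from the field in Theorem 1.3 by adjoining the ordinates of the $a_{ik}$. This does not change the transcendence degree, and $M$ is defined over $K$. Let $P_i\subseteq\widehat{K^s}$ be the image of the period pairing of $M_i$.

**Lemma 5.2.** *The rank of $P_i$ is $1+r_i$.*

**Proof.** We drop the index $i$. Let $y$ generate $T'(E)$, and let $H$ be the kernel of the map $x\mapsto\Phi_{K^s}(x\otimes y)$ on $T(M)$. We must show that $H=0$.

The module $H$ is stable under $\operatorname{Gal}(K^s/K)$. A generator of $T(E)$ maps to $\pm[q]$ in $\widehat L$, which is not zero. So $H\cap T(E)=0$, and $H$ embeds equivariantly in the trivial module $\mathbb Z_p^r$. Therefore every $x\in H$ is Galois-invariant. Let $c\in\mathbb Z_p^r$ be its image.

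The component $x_m$ of $M[p^m]$ is defined over $K$. Over $K^s$ it is a trivial torsor under $E[p^m]^0\cong\mu_{p^m}$, because $x\in H$. It therefore has exactly one $K^s$-point, which must be $K$-rational. This says that $\sum c_ka_k$ is divisible by $p^m$ in $E(K)\otimes\mathbb Z_p$, for every $m$.

Since $j(q)\notin C$, the group $E(K)$ is finitely generated by the Lang–Néron theorem [9]. Hence $\sum c_ka_k=0$ in $E(K)\otimes\mathbb Z_p$. The $a_k$ are linearly independent, so $c=0$ and $x=0$. $\square$

**Lemma 5.3.** *The sum of the $P_i$ in $\widehat{K^s}$ is direct.*

**Proof.** We use Notation 4.3. Let $\psi_i$ be the character by which $\operatorname{Gal}(K_0^s/K_0)$ acts on $T(E_i)\cong T'(E_i)$. The composition factors of the $\Sigma$-module $P_i\otimes\mathbb Q$ are among $\psi_i$ and $\psi_i^2$. It is enough to show that different indices have no composition factor in common.

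Otherwise Lemma 4.4 gives $\psi_i^a=\psi_l^b$ for some $i\ne l$ and $a,b\in\{1,2\}$. Comparing absolute values at a Frobenius element we get $a=b$. So $\psi_i=\psi_l$ after a finite extension of $K_0$, and a corresponding change of $U$.

At a closed point of $U$ with residue field $\kappa$, the unit eigenvalue $\alpha$ of an ordinary elliptic curve determines the other eigenvalue $|\kappa|/\alpha$. So for a prime $\ell\neq p$ the $\ell$-adic representations of $E_i$ and $E_l$ have the same Frobenius polynomials. By the Chebotarev density theorem they have isomorphic semisimplifications.

By the theorems of Zarhin and Mori (see [12], Chapter XII), the $\ell$-adic representation of an abelian variety over a finitely generated field of characteristic $p$ is semisimple and determines its isogeny class. So $E_i$ and $E_l$ are isogenous. By Tate's isogeny criterion [15] we get that $q_i^{a'}=q_l^{b'}$ for some $a',b'>0$, contrary to the hypothesis. $\square$

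**Proof of Theorem 1.3.** By Lemmas 5.2 and 5.3 we have $\delta(M)=\sum_i(1+r_i)$. By Example 4.2(a) the $q_i$ and $u_{ik}$ are periods of $M$ whose classes span the image of $\Phi_L$. The claim now follows from the last assertion of Theorem 1.8 and Lemma 2.2. $\square$

## 6. Serre–Tate coordinates

**Lemma 6.1.** *Let $Z=\operatorname{Spf}R$ be an integral closed formal subscheme of $\widehat{\mathcal A}_s$, and let $Y\subseteq\mathcal A$ be an irreducible subvariety through $s$. The following holds:*

(i) *the number $\tau(Z)$ is the rank of the period pairing of the universal abelian variety over the separable closure of $\operatorname{Frac}R$,*

(ii) *for every formal branch $Z'$ of $Y$ at $s$, the number $\tau(Z')$ is the rank of this pairing over $C(Y)^s$.*

**Proof.** Formal subtori of $\widehat{\mathbb G}_m^N$ correspond to saturated submodules of its character group $\mathbb Z_p^N$. The characters which are trivial on $Z$ form a saturated submodule, since $1+\mathfrak m$ is torsion-free. So $\tau(Z)$ is the rank of the $\mathbb Z_p$-module generated by $z_1,\dots,z_N$ in $1+\mathfrak m$. Claim (i) follows from Lemma 2.3(ii) and Example 4.2(b).

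Write $Z'=\operatorname{Spf}R'$, where $R'$ is the quotient of $\widehat{\mathcal O}_{Y,s}$ by a minimal prime. The ring $\mathcal O_{Y,s}$ is excellent, so $\operatorname{Frac}R'$ is separable over $C(Y)$. By Lemma 2.1(ii) the pairing has the same rank over the separable closures of these two fields. Now apply (i) to $Z'$. $\square$

**Proof of Theorem 1.6.** Write $Z=\operatorname{Spf}R$, and let $L$ be the separable closure of $\operatorname{Frac}R$. By Lemma 2.3(i) we may apply Theorem 1.8 to $L$ and to the pull-back $M$ of the universal abelian variety, with $r=0$.

The function fields $C(Y)$ and $C(V)=C(Y)(z_1,\dots,z_N)$ are subfields of $L$ over which $M$ is defined. Both contain generators of $\mathfrak m$, so
$$\rho(C(Y))=\rho(C(V))=\dim Z$$
by Lemma 2.3(iii). By Lemma 6.1 we have $\delta(M)=\tau(Y)$ and $\delta_L(M)=\tau(Z)$.

The $z_i$ are periods whose classes span the image of $\Phi_L$. So the last assertion of Theorem 1.8, with $K=C(V)$, gives $\dim V\ge\tau(Y)+\dim Z$. This is claim (i).

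Next apply Theorem 1.8 with $K=C(Y)$ and the empty set of periods. We get $\dim Y\ge\tau(Y)-\tau(Z)+\dim Z$, which is claim (ii).

Finally let $Z$ be a branch of an irreducible subvariety $B\subseteq\mathbb G_m^N$. Then $V\subseteq Y\times B$ and $\dim B=\dim Z$. So (i) gives $\dim Y\ge\tau(Y)$. The opposite inequality is trivial, and claim (iii) follows. $\square$
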